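\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\haf}{\operatorname{haf}}
\newcommand{\perm}{\operatorname{perm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{con}[theo]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Deterministic summation of stable polynomials:\\
hyperbolic polynomials and the planar monomer-dimer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a multi-affine polynomial with nonnegative coefficients and no zeros in
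a product of sectors. We show that, given access to its individual coefficients,
their sum can be computed within a factor $1\pm\varepsilon$ in deterministic
quasi-polynomial time. This applies to the sum of the mixed derivatives of a
positive hyperbolic polynomial, and to the number of bases of a matroid with the
half-plane property. We deduce a deterministic quasi-polynomial approximation
scheme for the number of $m$-matchings in a planar graph, for every $m$ and with
no restriction on the degrees. The same holds for the planar monomer-dimer model
at all activities, and for the planar ferromagnetic Ising model in a field.
\\[\baselineskip]
2020 Mathematics Subject Classification: 05A15, 05C70, 68W25, 82B20
\end{abstract}

\section{Introduction}

This paper is about computing the number of partial matchings in a graph, and
related sums attached to hyperbolic polynomials, deterministically and to any
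relative accuracy. View a symmetric nonnegative $n\times n$ matrix $B$ as a
weighted graph, and let $\haf_m B$ be the total weight of its $m$-matchings.
Grouping the matchings by the set $S$ of uncovered vertices gives
\begin{equation}\label{hafm}
\haf_m B=\sum_{\#S=n-2m}\haf B[S^c],
\end{equation}
where $\haf B[S^c]$ is the weight of the perfect matchings of the subgraph
induced on the complement of $S$. For a bipartite graph with incidence matrix
$A$ this is $\perm_m A$, the sum of the $m\times m$ subpermanents. Friedland and
Gurvits \cite{FG} treated $\perm_m A$ as a special case of
\begin{equation}\label{Dm}
D_m(q)=\sum_{i_1<\dots<i_m}
\frac{\partial^m q}{\partial x_{i_1}\cdots\partial x_{i_m}}(0),
\end{equation}
where $q$ is a positive hyperbolic polynomial of degree $m$ in $n$ variables.
Their lower bounds for $D_m(q)$ yield a deterministic polynomial-time algorithm,
based on evaluations of $q$, with approximation ratio at most $2n^n/n!$.

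There are two separate difficulties in (\ref{hafm}) and (\ref{Dm}): to compute
one term, and to add exponentially many terms. The second is serious by itself.
For a planar graph each term of (\ref{hafm}) is a Pfaffian \cite{Kas}, and yet
counting all matchings is $\#P$-complete \cite{Jer}.

Randomized algorithms overcome the second difficulty by Markov chains. See
\cite{JS} for the monomer-dimer model and \cite{FM,AOR} for stable polynomials.
The closest work to ours is that of Alimohammadi, Anari, Shiragur and Vuong
\cite{AASV}, who introduced sector stability and used it to give a randomized
approximation scheme for $m$-matchings in planar graphs. Randomized schemes are
also known for the permanent \cite{JSV} and, recently, for the hafnian of any
graph \cite{OAI}.

Much less is known for deterministic algorithms. Correlation decay \cite{BGKNT}
and Taylor interpolation \cite{Bar,PR} approximate the matching polynomial in
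polynomial time when the degrees and the activity are bounded. For
$m$-matchings, \cite{JPSS} assumes bounded degrees and keeps $m$ a fixed
fraction below the maximum. Without such restrictions these methods take time
$\exp(n^{\Omega(1)})$. The recent polynomial-time algorithms for the permanent
have ratio $(1+\varepsilon)^n$ \cite{DJ} and $e^{o(n)}$ \cite{KLM}. The bases of
a matroid can be counted within a factor exponential in the rank \cite{AOV}, and
for general matroids given by an oracle no deterministic polynomial-time
algorithm has ratio $2^{o(n/\log^2n)}$ \cite{ABF}.

Our main result, Theorem \ref{main}, says that for stable polynomials the
summation can be derandomized at quasi-polynomial cost. Let
\[
p(x)=\sum_{S}w(S)\prod_{i\in S}x_i,\qquad w(S)\ge0,
\]
have no zeros when all the $x_i$ lie in a fixed sector around the positive axis.
Suppose that we can compute any one $w(S)$, that these numbers have at most $L$
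bits, and that we know one $S$ with $w(S)>0$. Then $\sum_Sw(S)$ can be computed
deterministically within a factor $1\pm\varepsilon$ in time
\[
N^{O(\log^4N)},\qquad N=n+L+1/\varepsilon .
\]
In particular $D_m(q)$ can be approximated in this time from its individual
terms, and $\haf_mB$ can be approximated in this time, with no oracle, for every
planar graph and every $m$. To our knowledge no deterministic approximation
scheme with running time $\exp(n^{o(1)})$ was known for either problem, even for
counting all the matchings of a planar graph. Our oracle is not the one in
\cite{FG}, and the theorem does not compute a single permanent of a general
matrix; see \S7.4.

The proof uses Taylor interpolation, but only over a bounded distance and only
to obtain a crude local model of $\log p$. With this model we write $p$ at a
given point, to very high accuracy, as a short \emph{positive} combination of
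its values at points where the underlying measure is more concentrated. The
error of this formula does not depend on the error of the model. This is why
errors do not accumulate, as they do in repeated analytic continuation.

Several ingredients are borrowed. The interpolation is Barvinok's \cite{Bar}.
The splitting of a measure by random external fields is a localization scheme in
the sense of Eldan and Chen \cite{Eld,CE}, and is related to the polarizing
walks of \cite{CHHL}. Reducing a measure by Carath\'eodory's theorem while
keeping its moments appears in \cite{KM,LL}, and pessimistic estimators in
\cite{Rag}. Passing estimates along a path of parameters is as in \cite{JSV}.

The paper is arranged as follows. In \S2 we collect the facts about sector
stability that we need. In \S3 we construct the local models. In \S4 we
introduce a potential which measures concentration. In \S5 we prove the
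quadrature formula, and in \S6 the main theorem. The applications are in \S7.

\section{Sector stable polynomials}

\textbf{Definitions and Notations}
\begin{enumerate}
\item Let $\Omega=\{-1,1\}^n$. We identify $\sigma\in\Omega$ with the set
$\{i:\sigma_i=1\}$. We write $d(\sigma,\tau)$ for the Hamming distance, and
$\sigma^T=\prod_{i\in T}\sigma_i$.

\item A \emph{weight} is a function $w:\Omega\to[0,\infty)$ which is not
identically zero. Its polynomial is $p_w(x)=\sum_Sw(S)\prod_{i\in S}x_i$. For
$\theta\in\C^n$ put
\[
M_T(\theta)=\sum_\sigma w(\sigma)\,\sigma^Te^{\theta\cdot\sigma},\qquad
Z(\theta)=M_\emptyset(\theta).
\]
For real $\theta$, $\E_\theta$ and $\Pr_\theta$ refer to the probability measure
proportional to $w(\sigma)e^{\theta\cdot\sigma}$.

\item Let $0<\alpha\le\pi/4$. The weight $w$ is \emph{$\alpha$-stable} if
$Z(\theta)\ne0$ whenever $|\Im\theta_i|<\alpha$ for all $i$. Substituting
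$x_i=e^{2\theta_i}$, this says that $p_w(x)\neq0$ whenever all $x_i\ne0$ and
$|\arg x_i|<2\alpha$. The case $\alpha=\pi/4$ is the \emph{half-plane property}.

\item For an $\alpha$-stable $w$ and real $\theta$, let $F_\theta(u)$ be the
branch of $\log\big(Z(\theta+u)/Z(\theta)\big)$ on $\{|\Im u_i|<\alpha\}$ with
$F_\theta(0)=0$.

\item $\cB(R,\eta)=\{u\in\C^n:\ |\Re u_i|\le R,\ |\Im u_i|\le\eta
\text{ for all }i\}$.
\end{enumerate}

Throughout, $\alpha$ is fixed and implied constants depend only on $\alpha$. We
assume that $n\ge4$. In \S\S3--6, $w$ is an $\alpha$-stable weight.

\begin{lemma}\label{basic}
Let $w$ be $\alpha$-stable and put $C_0=1/\sin(\alpha/2)$.
\begin{enumerate}
\item If $|\Im\theta_j|\le\alpha/2$ for all $j$, then
$|\partial_i\log Z(\theta)|\le C_0$ for all $i$.
\item For the same $\theta$ and every $T$,
$|M_T(\theta)|\le e^{C_0\#T}|Z(\theta)|$.
\item Given one point of $\supp w$ and any $\xi\in\Omega$, a point of $\supp w$
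nearest to $\xi$ can be found in time $n^{O(1)}$, using only tests of whether
$w(\sigma)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. As a function of $\theta_i$ we have $Z=c_+e^{\theta_i}+c_-e^{-\theta_i}$. If
$c_+c_-=0$, the logarithmic derivative is $\pm1$. Otherwise it is
$\coth(\theta_i-\zeta)$, where $\zeta+\pi\sqrt{-1}\,\mathbb Z$ is the set of
zeros. Each zero has imaginary part at least $\alpha$ in modulus. So
$\Im(\theta_i-\zeta)$ is at distance at least $\alpha/2$ from $\pi\mathbb Z$.
Now use $|\coth z|\le1/|\sin\Im z|$.

2. Since $e^{\sigma_i}-e^{-\sigma_i}=2\sigma_i\sinh1$,
\[
M_T(\theta)=(2\sinh1)^{-\#T}\sum_{\xi\in\{-1,1\}^T}\xi^TZ(\theta+\xi),
\]
where $\xi$ is extended by zero outside $T$. By part 1 each term has modulus at
most $e^{C_0\#T}|Z(\theta)|$.

3. We first bound the edges of the convex hull of $\supp w$, as in \cite{AASV}.
Let $[\sigma,\tau]$ be an edge, and let the functional $c\in\R^n$ attain its
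maximum exactly on it. The edge contains no other point of $\Omega$, so
\[
e^{-s\,c\cdot\tau}Z(\theta+sc)\longrightarrow
w(\sigma)e^{\theta\cdot\sigma}+w(\tau)e^{\theta\cdot\tau}\qquad(s\to\infty).
\]
By Hurwitz's theorem the limit has no zeros in $\{|\Im\theta_i|<\alpha\}$. This
forces $2\alpha\,d(\sigma,\tau)\le\pi$.

The function $d(\cdot,\xi)$ is affine. Hence any point of $\supp w$ which does
not minimize it can be improved along an edge, that is, by changing at most
$\pi/(2\alpha)$ coordinates. There are at most $n$ improvements.
\end{proof}

\noindent\textbf{Examples of stable weights}
\begin{enumerate}
\item Let $q$ be \emph{positive hyperbolic}. This means that $q$ is homogeneous
of degree $m$, positive on positive vectors, and that $t\mapsto q(x+tu)$ has
only real roots for all $x\in\R^n$ and $u>0$. Let $w(S)$ be the coefficient of
$\prod_{i\in S}x_i$ in $q$. If $w\not\equiv0$, it is $\pi/4$-stable.

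\item The weight $w(S)=\haf B[S^c]$ is $\pi/4$-stable. Here the hafnian is $0$
for odd order and $1$ for order zero.

\item The restriction of the weight in Example 2 to the sets of one given size
is $\pi/8$-stable, unless it is zero.

\item Give the edges of a graph weights $t_e\in(0,1)$ and the vertices weights
$s_v\in[0,1)$. Let $\partial F$ be the set of vertices of odd degree in an edge
set $F$. Then
$w(S)=\prod_{v\in S}s_v\sum_{\partial F=S}\prod_{e\in F}t_e$ is $\pi/4$-stable.
\end{enumerate}

\begin{proof}
All four facts are known.

1. The coefficients of $q$ are nonnegative \cite{FG}. If all $\Re x_i>0$, then
$\sqrt{-1}\,x=-\Im x+\sqrt{-1}\,\Re x$, so $q(x)\ne0$ by hyperbolicity. The
multi-affine part of a polynomial with the half-plane property has this property
or is zero \cite{COSW}.

2. This is the theorem of Heilmann and Lieb \cite{HL}.

3. We recall the argument of \cite{AASV}. Let $p$ be the polynomial of Example
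2, with homogeneous parts $p_j$ and extreme degrees $j_0\le j_1$. Fix $x$ with
all $|\arg x_i|<\pi/4$. By Hurwitz's theorem $p_{j_0}(x)p_{j_1}(x)\neq0$. All
degrees have the same parity, so $p(tx)=t^{j_0}f(t^2)$ with $f(0)\ne0$ and
$\deg f=(j_1-j_0)/2$. For $t\ne0$ with $|\arg t|\le\pi/4$ we have $p(tx)\ne0$.
So all zeros of $f$ have negative real part. By the Gauss--Lucas theorem
$f^{(l)}(0)\ne0$ for $l\le\deg f$, that is, $p_{j_0+2l}(x)\ne0$.

4. We have
$2^np_w(x)=\sum_\sigma\prod_{uv}(1+t_{uv}\sigma_u\sigma_v)
\prod_v(1+s_vx_v\sigma_v)$, where the first product is over the edges. If
$s_v>0$ and $\Re x_v>0$ then $|1-s_vx_v|<|1+s_vx_v|$, and the Lee--Yang theorem
\cite{LY} applies. Vanishing $s_v$ are handled by Hurwitz's theorem.
\end{proof}

\section{Local models}

The following lemma is Barvinok's interpolation in the form that we need. Its
constants do not depend on $n$.

\begin{lemma}\label{interp}
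Let $R\ge1$ and $0<\eta\le1$. There are constants $C$ and $\rho<1$, and rational
numbers $\gamma_{k,j}$ for $0\le j\le k$, computable in time polynomial in $k$
and with $|\gamma_{k,j}|\le C^k$, such that the following holds. Let $f$ be
holomorphic near $\cB(2R,2\eta)$, with $|f|\le M$ on this set, and let $f_j$ be
the homogeneous terms of its Taylor series at $0$. Then
\[
\Big|f(u)-\sum_{j=0}^k\gamma_{k,j}f_j(u)\Big|\le CM\rho^k
\qquad\text{for }u\in\cB(R,\eta).
\]
\end{lemma}

\begin{proof}
Let $V\subset\C$ be the open $\eta/(R+\eta)$-neighborhood of $[0,1]$. For
$\zeta\in V$ and $u\in\cB(R,\eta)$ we have $\zeta u\in\cB(2R,2\eta)$. By
\cite[Lemma 2.2.3]{Bar} there is a real polynomial $\psi$, with $\psi(0)=0$ and
$\psi(1)=1$, which maps a disc $|z|\le1/\rho$ into $V$ for some $\rho<1$. After
a small perturbation its coefficients are rational.

The function $z\mapsto f(\psi(z)u)$ is bounded by $M$ on this disc. So its
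Taylor polynomial of degree $k$, evaluated at $z=1$, is within
$M\rho^{k+1}/(1-\rho)$ of $f(u)$. That value is $\sum_j\gamma_{k,j}f_j(u)$,
where $\gamma_{k,j}$ is the sum of the coefficients of $\psi^j$ of degree at
most $k$.
\end{proof}

\begin{defn}
A \emph{model at} $\theta\in\R^n$ is a real polynomial $P$ such that
$|P-F_\theta|\le1/n$ on $\cB(8,\alpha/4)$.
\end{defn}

\begin{lemma}\label{model}
There are $k=O(\log n)$ and $\delta_0=n^{-O(\log n)}$, with $\delta_0\le1/4$,
for which the following holds. Let $\theta$ be real. From numbers $\hat M_T$
with
\[
|\hat M_T-M_T(\theta)|\le\delta_0Z(\theta)\qquad(\#T\le k)
\]
one can compute a model at $\theta$, of degree at most $k$, in time $n^{O(k)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}, $|F_\theta|\le17C_0n$ on $\cB(16,\alpha/2)$. Let $F_j$ be
the homogeneous terms of $F_\theta$. By Lemma \ref{interp}, for some
$k=O(\log n)$ the polynomial $\sum_{j\le k}\gamma_{k,j}F_j$ is within $1/(2n)$
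of $F_\theta$ on $\cB(8,\alpha/4)$.

Put $G_j(u)=\E_\theta(u\cdot\sigma)^j/j!$. Then $e^{F_\theta}=\sum_jG_j$, so
\[
F_j=\sum_{r\ge1}\frac{(-1)^{r-1}}{r}
\sum_{\substack{j_1+\dots+j_r=j\\ j_1,\dots,j_r\ge1}}G_{j_1}\cdots G_{j_r}.
\]
For $j\le k$ the coefficients of $G_j$ are determined by the moments
$\E_\theta\sigma^T$ with $\#T\le k$. The ratios $\hat M_T/\hat M_\emptyset$ give
these moments within $4\delta_0\le1$.

Measure polynomials by the sum of the moduli of their coefficients. Then $G_j$
has norm at most $n^j$, and we know it within $4\delta_0n^j$. There are
$2^{j-1}$ compositions of $j$, so we know $F_j$ within $4\delta_0(4n)^j$. The
resulting error on $\cB(8,\alpha/4)$ is at most $4\delta_0kC^k(36n)^k$. This is
less than $1/(4n)$ for a suitable $\delta_0=n^{-O(k)}$, which leaves room to
round the coefficients.
\end{proof}

From now on $k$ and $\delta_0$ are the numbers given by this lemma.

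\section{A potential function}

We measure concentration against a guess for $\sigma$, with a level of
confidence in each coordinate. Let $\ell$ be the least odd integer with
$\ell\ge\log_2(2n)$, and put
\[
\kappa=\frac1{8\ell},\qquad I=\{z\in\mathbb Z:\ z\text{ odd},\ |z|\le\ell\}.
\]
For an odd integer $z$ let $[z]$ be the nearest element of $I$. For $z\in I$
define
\[
g(z)=\begin{cases}2^{-z},&z>0,\\ |z|,&z<0,\end{cases}\qquad
h(z)=1+\kappa g(z),\qquad
h^+(z)=\begin{cases}h(z),&z>0,\\(1+\kappa)h(z),&z<0.\end{cases}
\]
Thus $1\le h\le9/8$ and $h\le h^+\le2$.

\begin{defn}
A \emph{label} is a vector $a\in I^n$. It is \emph{anchored} if
$\sign a\in\supp w$. For $\theta\in\R^n$ put
\[
\Phi(\theta,a)=\log\E_\theta\prod_{i=1}^nh(a_i\sigma_i).
\]
\end{defn}

\begin{lemma}\label{pot}
Let $a$ be a label, let $\tau=\sign a$, and let $\theta\in\R^n$.
\begin{enumerate}
\item $\Pr_\theta\big(d(\sigma,\tau)>r\big)\le e^{\Phi(\theta,a)}(1+\kappa)^{-r}$.
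\item Put $v_i=\frac12\log\big(h(-a_i)/h(a_i)\big)$. Then
$\kappa/8\le\tau_iv_i\le1$, and $\Phi(\theta+sv,a)\le\Phi(\theta,a)$ for all
$s\ge0$.
\item Given one point of $\supp w$, one can compute in time $n^{O(1)}$ an
anchored label $a^*$ such that
\[
\prod_ih(a^*_i\sigma_i)\le\prod_ih^+(a_i\sigma_i)\qquad
\text{for all }\sigma\in\supp w.
\]
\item For $z\in I$ put
$\bar h(z)=\frac{15}{16}h^+([z+2])+\frac1{16}h^+([z-2])$. Then
$\bar h(z)\le e^{1/n}h(z)^{1-\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $\prod_ih(a_i\sigma_i)\ge(1+\kappa)^{d(\sigma,\tau)}$. Apply Markov's
inequality.

2. For $z>0$ the ratio $h(-z)/h(z)$ lies between $(1+\kappa)/(1+\kappa/2)$ and
$9/8$. This gives the bounds on $v_i$. Moreover $\prod_ih(a_i\sigma_i)$ is a
constant multiple of $e^{-v\cdot\sigma}$. The derivative of
$\E_{\theta+sv}e^{-v\cdot\sigma}$ in $s$ is the covariance of
$e^{-v\cdot\sigma}$ and $v\cdot\sigma$, which is nonpositive.

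3. Use Lemma \ref{basic} to find $\tau^*\in\supp w$ nearest to $\tau$. Put
$a_i^*=a_i$ if $\tau_i^*=\tau_i$, and $a^*_i=\tau^*_i$ otherwise. In the second
case $h(a_i^*\sigma_i)\le1+\kappa\le(1+\kappa)h(a_i\sigma_i)$. For
$\sigma\in\supp w$ this case occurs $d(\tau^*,\tau)\le d(\sigma,\tau)$ times,
and $d(\sigma,\tau)$ is the number of $i$ with $a_i\sigma_i<0$.

4. Write $h^+=1+\kappa g^+$ and $\bar h=1+\kappa\bar g$. Then $g^+=g$ on positive
arguments, and $g^+\le g+9/8$ on negative ones. Direct substitution gives
\[
\begin{array}{c|ccccc}
z& z=\ell&3\le z<\ell& z=1& z=-1& z\le-3\\ \hline
\rule{0pt}{13pt}\bar g(z)\le&\frac{19}{16}2^{-\ell}&\frac{31}{64}2^{-z}&\frac14&
\frac{93}{128}&|z|-\frac58
\end{array}
\]
Since $2^{1-\ell}\le1/n$ and $2\kappa=1/(4\ell)$, in every case
$\bar g\le(1-2\kappa)g+1/n$. Put $x=\kappa g(z)\in[0,1]$. Then
\[
\frac{1+(1-2\kappa)x}{1+x}=1-\frac{2\kappa x}{1+x}\le e^{-\kappa x}
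\le(1+x)^{-\kappa}.
\]
Hence $\bar h(z)\le(1+1/n)\big(1+(1-2\kappa)x\big)\le e^{1/n}h(z)^{1-\kappa}$.
\end{proof}

\section{A positive quadrature formula}

Put $b=\frac12\log15<2$, so that $e^b/(2\cosh b)=15/16$. Averaging over the
$2^n$ points $\theta+by$, $y\in\Omega$, recovers $M_T(\theta)$ exactly, up to
the factor $(\cosh b)^n$. The next theorem replaces this average by a short one,
which uses only points of smaller potential.

\begin{theo}\label{quad}
Let $\theta,\theta'\in\R^n$ satisfy $\|\theta-\theta'\|_\infty\le1$, and let
$0<\delta\le1/4$. Suppose that we are given a model $P$ at $\theta'$ of degree
at most $k$, a point of $\supp w$, a label $a$, and a number
$\Lambda\ge\Phi(\theta,a)$. Then in time $n^{O(\log(n/\delta))}$ one can compute
a set $Y\subset\Omega$ and, for each $y\in Y$, a number $\omega_y>0$ and an
anchored label $a_y$, such that
\begin{align}
\Big|M_T(\theta)-\sum_{y\in Y}\omega_yM_T(\theta+by)\Big|
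&\le\big(\delta+e^{6-\kappa\Lambda/2}\big)Z(\theta)&&(\#T\le k),\label{q1}\\
\Phi(\theta+by,a_y)&\le(1-\kappa/2)\Lambda&&(y\in Y).\label{q2}
\end{align}
\end{theo}

\begin{proof}
The algorithm uses only the support of $w$. So in the analysis we may rescale
$w$ and assume that $Z(\theta')=1$. We first work in exact arithmetic.

\medskip\noindent\emph{Step 1: an exact splitting identity.}
For $y\in\{-1,0,1\}^n$ put $\theta_y=\theta+by$. For $s=\pm1$ define
\[
\chi_i(\pm1,s)=h^+([a_i\pm2]s),\qquad\chi_i(0,s)=\bar h(a_is),
\]
and let
\[
W(y)=\sum_\sigma w(\sigma)e^{\theta_y\cdot\sigma}\prod_i\chi_i(y_i,\sigma_i).
\]
By the choice of $b$,
$e^{bs}\chi_i(1,s)+e^{-bs}\chi_i(-1,s)=2\cosh b\cdot\chi_i(0,s)$. Let $e_i$ be
the $i$-th unit vector. If $y_i=0$, then $f=W$ and each $f(y)=M_T(\theta_y)$
satisfy
\begin{equation}\label{split}
f(y)=\frac{f(y+e_i)+f(y-e_i)}{2\cosh b}.
\end{equation}
Part 4 of Lemma \ref{pot} and Jensen's inequality give
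\begin{equation}\label{W0}
W(0)\le e\,Z(\theta)\,\E_\theta\Big(\prod_ih(a_i\sigma_i)\Big)^{1-\kappa}
\le e^{1+(1-\kappa)\Lambda}Z(\theta).
\end{equation}

\noindent\emph{Step 2: what the model gives.}
Since $1\le\chi_i\le2$, we can write
$\prod_i\chi_i(y_i,\sigma_i)=c(y)e^{t(y)\cdot\sigma}$ with explicit $c(y)>0$ and
$\|t(y)\|_\infty\le1$. Thus $W(y)=c(y)Z(\theta_y+t(y))$. Put
\[
\tilde Z(y)=e^{P(\theta_y-\theta')},\qquad
\tilde W(y)=c(y)\,e^{P(\theta_y+t(y)-\theta')}.
\]
Both arguments of $P$ lie in $[-4,4]^n$. So $\tilde Z(y)$ and $\tilde W(y)$
equal $Z(\theta_y)$ and $W(y)$ up to factors $e^{\pm1/n}$.

The model also gives a much finer statement. Consider the entire function
\[
r_T(u)=M_T(\theta'+u)\,e^{-P(u)},\qquad\#T\le k.
\]
By the definition of a model and Lemma \ref{basic},
$|r_T|\le e^{1+C_0k}=n^{O(1)}$ on $\cB(8,\alpha/4)$. Put $\eta=\delta/(24n)$. By
Lemma \ref{interp} there is $K=O(\log(n/\delta))$ such that each $r_T$ is within
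$\eta$ of a polynomial of degree at most $K$ on $[-4,4]^n$. Hence there are
polynomials $\pi_T$ of degree at most $K$ with
\begin{equation}\label{fine}
\big|M_T(\theta_y)-\tilde Z(y)\pi_T(y)\big|\le\eta\,\tilde Z(y)
\qquad\text{for all }y\in\{-1,0,1\}^n.
\end{equation}
The algorithm does not need to know $\pi_T$.

\medskip\noindent\emph{Step 3: splitting and compression.}
We construct nonnegative measures $\omega^0,\dots,\omega^n$, where $\omega^i$ is
supported in $\{-1,1\}^i\times\{0\}^{n-i}$. Let $\omega^0$ be the unit mass at
$0$. To obtain $\omega^i$, first replace each atom $y$ of $\omega^{i-1}$ by the
two atoms $y\pm e_i$, each with $1/(2\cosh b)$ times its mass. By (\ref{split})
this does not change the integrals of $W$ and of $M_T(\theta_y)$.

Next consider the $\mu\le(n+1)^K+1$ functions
\begin{equation}\label{tests}
\tilde W(y)\qquad\text{and}\qquad\tilde Z(y)\,y^U\quad(\#U\le K).
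\end{equation}
By Carath\'eodory's theorem there is a nonnegative measure, supported on at most
$\mu$ of the present atoms, with the same integrals of these functions. It is
found by Gaussian elimination. Call it $\omega^i$.

On the present atoms $\pi_T$ is a linear combination of the monomials $y^U$,
$\#U\le K$. So the compression preserves the integrals of $\tilde Z\pi_T$ and of
$\tilde Z$. By (\ref{fine}),
\[
\Big|\int M_T(\theta_y)\,d\omega^i-\int M_T(\theta_y)\,d\omega^{i-1}\Big|
\le2\eta\int\tilde Z\,d\omega^i\le6\eta\int Z(\theta_y)\,d\omega^{i-1}.
\]
The case $T=\emptyset$ shows that
$\int Z(\theta_y)\,d\omega^i\le(1+6\eta)^iZ(\theta)\le2Z(\theta)$. Summing over
$i$, we get
\begin{equation}\label{err}
\Big|\int M_T(\theta_y)\,d\omega^n-M_T(\theta)\Big|\le12n\eta\,Z(\theta)
=\frac\delta2\,Z(\theta).
\end{equation}
The compression also preserves the integral of $\tilde W$, so it increases that
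of $W$ by a factor at most $e^{2/n}$. By (\ref{W0}),
\begin{equation}\label{Wn}
\int W\,d\omega^n\le e^{3+(1-\kappa)\Lambda}Z(\theta).
\end{equation}

\noindent\emph{Step 4: discarding the bad points.}
Put $\Lambda'=(1-\kappa/2)\Lambda$. Let $Y$ consist of the atoms $y$ of
$\omega^n$ with $\tilde W(y)\le e^{\Lambda'-1}\tilde Z(y)$, and let $\omega_y$ be
their masses. Let $a_y$ be the anchored label obtained from $([a_i+2y_i])_i$ by
part 3 of Lemma \ref{pot}. For $y\in Y$,
\[
e^{\Phi(\theta_y,a_y)}\le\frac{W(y)}{Z(\theta_y)}\le e^{2/n+\Lambda'-1}
\le e^{\Lambda'-1/2},
\]
which proves (\ref{q2}). Any other atom satisfies
$|M_T(\theta_y)|\le Z(\theta_y)\le e^{2-\Lambda'}W(y)$. By (\ref{Wn}) these atoms
contribute at most $e^{5-\kappa\Lambda/2}Z(\theta)$ in total. Together with
(\ref{err}) this proves (\ref{q1}).

\medskip\noindent\emph{Step 5: rounding.}
The values of $\tilde Z$ and $\tilde W$ lie in the range $e^{\pm O(n)}$. Compute
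them, and $1/(2\cosh b)$, with relative error $2^{-\beta}$, and do the
elimination exactly with these rational values. After each compression delete
the atoms which carry less than a fraction $2^{-\beta}/\mu$ of
$\int\tilde Z\,d\omega^i$, and round the remaining masses to $\beta$ significant
bits.

By (\ref{fine}), $|\pi_T(y)|\le3$. So in one step these changes move the
integral of $M_T$ by $O(2^{-\beta})$ times that of $Z$. They increase the
integral of $W$ by a factor at most $1+O(2^{-\beta})$. For a suitable
$\beta=O(\log(n/\delta))$ they are absorbed by the slack left in (\ref{q1}) and
(\ref{q2}). All numbers now have length polynomial in $n$ and $\mu$, and the
time bound follows.
\end{proof}

\section{The main theorem}

\begin{theo}\label{main}
Fix $0<\alpha\le\pi/4$. Let $w$ be an $\alpha$-stable weight on $\{-1,1\}^n$
whose values are rational, with numerators and denominators at most $2^L$. There
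is a deterministic algorithm which, given an oracle for $w$, a point
$\sigma^0\in\supp w$, and numbers $L$ and $\varepsilon\in(0,1)$, computes
$\hat Z$ with
\[
(1-\varepsilon)\sum_\sigma w(\sigma)\le\hat Z
\le(1+\varepsilon)\sum_\sigma w(\sigma)
\]
in time $N^{O(\log^4N)}$, where $N=n+L+1/\varepsilon$. It suffices that the
oracle return $w(\sigma)$ with a suitable relative error $N^{-O(\log N)}$.
\end{theo}

\begin{proof}
Choose the parameters
\[
D=\Big\lceil\frac2\kappa\log n\Big\rceil,\qquad
\delta=\frac{\min(\delta_0,\varepsilon)}{4(D+1)},\qquad
\varepsilon_j=4(j+1)\delta,
\]
\[
\Lambda_0=\frac2\kappa\Big(6+\log\frac1\delta\Big),\qquad
\Lambda_j=(1-\kappa/2)^{-j}\Lambda_0 .
\]
Then $D=O(\log^2N)$, $\log(1/\delta)=O(\log^2N)$, $\Lambda_0=O(\log^3N)$ and
$\Lambda_D\ge n$. We allow the oracle a relative error $\delta$.

For $j=0,\dots,D$ we define a procedure $\mathrm{Sum}_j(\theta,a)$. Its input is
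a real vector $\theta$ and an anchored label $a$ with
$\Phi(\theta,a)\le\Lambda_j$. Its output is a list of numbers $\hat M_T$ with
\begin{equation}\label{spec}
|\hat M_T-M_T(\theta)|\le\varepsilon_jZ(\theta)\qquad(\#T\le k).
\end{equation}
The vector $\sigma^0$ is itself an anchored label, and
$\Phi(0,\sigma^0)\le n\le\Lambda_D$. So the number $\hat M_\emptyset$ returned by
$\mathrm{Sum}_D(0,\sigma^0)$ is the required $\hat Z$. Below, $\tau=\sign a$.

\medskip\noindent\emph{The case $j=0$.}
Let $r=\lceil(\Lambda_0+\log(1/\delta))/\log(1+\kappa)\rceil=O(\log^4N)$. In the
definition of $M_T(\theta)$ keep only the terms with $d(\sigma,\tau)\le r$. By
part 1 of Lemma \ref{pot} the omitted terms total at most $\delta Z(\theta)$.
The errors of the oracle and of rounding add at most $2\delta Z(\theta)$. So
(\ref{spec}) holds.

\medskip\noindent\emph{The case $j\ge1$.}
Let $v$ be as in part 2 of Lemma \ref{pot}, and put $\theta^s=\theta+sv$. Then
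\[
\Phi(\theta^s,a)\le\Lambda_j\quad\text{and}\quad
\|\theta^s-\theta^{s+1}\|_\infty\le1\qquad(s\ge0).
\]
Let $s_0$ be an integer which exceeds
$\frac4\kappa\big(2\|\theta\|_1+2L+n+\log(1/\delta)\big)$ by at most $2$. Recall
that $w(\tau)>0$, and note that $v\cdot(\tau-\sigma)\ge\kappa/4$ for
$\sigma\ne\tau$. Hence for such $\sigma$
\[
\frac{w(\sigma)e^{\theta^{s_0}\cdot\sigma}}{w(\tau)e^{\theta^{s_0}\cdot\tau}}
\le2^{2L}e^{2\|\theta\|_1-s_0\kappa/4}\le2^{-n}\delta .
\]
So the single term $\sigma=\tau$ gives estimates satisfying (\ref{spec}) at
$\theta^{s_0}$.

Suppose that we have such estimates at $\theta^{s+1}$, where $0\le s<s_0$. Since
$\varepsilon_j\le\delta_0$, Lemma \ref{model} gives a model at $\theta^{s+1}$.
Apply Theorem \ref{quad} to the points $\theta^s$ and $\theta^{s+1}$, with
$\Lambda=\Lambda_j$. By (\ref{q2}) every pair $(\theta^s+by,a_y)$, $y\in Y$, is a
valid input of $\mathrm{Sum}_{j-1}$. Call this procedure on each pair, and add
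the outputs with the weights $\omega_y$.

We have $e^{6-\kappa\Lambda_j/2}\le\delta$, so the right-hand side of (\ref{q1})
is at most $2\delta Z(\theta^s)$. In particular
$\sum_y\omega_yZ(\theta^s+by)\le(1+2\delta)Z(\theta^s)$. Because the weights are
positive, the total error, divided by $Z(\theta^s)$, is at most
\[
2\delta+(1+2\delta)\varepsilon_{j-1}\le\varepsilon_{j-1}+3\delta
=\varepsilon_j-\delta .
\]
The remaining $\delta$ covers rounding. Thus (\ref{spec}) holds at $\theta^s$.
This bound does not involve the error at $\theta^{s+1}$, which entered only
through the model. After $s_0$ steps we have (\ref{spec}) at $\theta^0=\theta$.

\medskip\noindent\emph{Running time.}
A recursive call is made at a point of $1$-norm at most $\|\theta\|_1+n(s_0+b)$.
So $\|\theta\|_1+N$ grows by a factor $N^{O(1)}$ from one level to the next.
Therefore $\|\theta\|_1$ and $s_0$ are at most $N^{O(D)}=N^{O(\log^2N)}$
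throughout. Every $e^{2\theta_i}$ is a rational number of length
$N^{O(\log^2N)}$, so the exponentials can be evaluated to the required relative
accuracy within a bound of the same form.

Also $\#Y=N^{O(\log^2N)}$. Hence a call with $j\ge1$ does $N^{O(\log^2N)}$ work
and makes $N^{O(\log^2N)}$ further calls. The depth is $D=O(\log^2N)$, and a
call with $j=0$ adds $n^{O(r)}$ terms. The total time is $N^{O(\log^4N)}$.
\end{proof}

\section{Algorithmic applications}

In this section an \emph{approximation scheme} is a deterministic algorithm with
relative error at most $\varepsilon$, and $N$ is the input size plus
$1/\varepsilon$.

\subsection{Positive hyperbolic polynomials and matroids}

Theorem \ref{main} and Example 1 give the following.

\begin{corol}
Let $q$ be a positive hyperbolic polynomial of degree $m$ in $n$ variables, with
rational coefficients of at most $L$ bits. Suppose that we have an oracle for
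the individual terms of (\ref{Dm}), and know one nonzero term. Then $D_m(q)$ has
an approximation scheme with running time $N^{O(\log^4N)}$, where
$N=n+L+1/\varepsilon$.
\end{corol}

\begin{corol}
Let a matroid on $n$ elements be given by an independence oracle, and suppose
that its basis generating polynomial has the half-plane property. Then the
number of its bases has an approximation scheme with running time
$N^{O(\log^4N)}$, where $N=n+1/\varepsilon$.
\end{corol}

\begin{proof}
Let $w$ be the indicator of the bases, and find $\sigma^0$ greedily.
\end{proof}

This contrasts with the oracle lower bound of \cite{ABF} for general matroids.

\subsection{Sums of subhafnians and subpermanents}

\begin{theo}\label{planar}
For planar graphs with nonnegative rational edge weights $B$, each of the
following has an approximation scheme with running time $N^{O(\log^4N)}$.
\begin{enumerate}
\item The weight $\haf_mB$ of the $m$-matchings, where $m$ is part of the input.
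\item The monomer-dimer partition function
$\sum_S\haf B[S^c]\prod_{i\in S}x_i$, where the positive rational monomer
weights $x_i$ are part of the input.
\end{enumerate}
\end{theo}

\begin{proof}
Induced subgraphs of a planar graph are planar. So each $\haf B[S^c]$ can be
computed exactly in polynomial time \cite{Kas}, and it has polynomial length.

For part 1 use Example 3. By Edmonds' algorithm \cite{Edm} we either find an
$m$-matching of positive weight, whose uncovered set is $\sigma^0$, or conclude
that $\haf_mB=0$. For part 2 use Example 2. Multiplying the variables by
positive numbers preserves stability, and we take $\sigma^0$ to be the set of
all vertices. In both cases Theorem \ref{main} applies.
\end{proof}

The proof used planarity only to compute the terms, and Theorem \ref{main}
tolerates a quasi-polynomially small error in them. This gives a general
reduction.

\begin{corol}
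Let $\mathcal C$ be a class of nonnegative symmetric rational matrices which is
closed under taking principal submatrices. If $\haf B$ has a quasi-polynomial
approximation scheme on $\mathcal C$, then so does $\haf_mB$, with $m$ part of
the input. The same holds for $\perm A$ and $\perm_mA$ on any class of
nonnegative rational matrices closed under taking submatrices.
\end{corol}

\subsection{The planar Ising model in a field}

For the ferromagnetic Ising model there is a randomized scheme \cite{JS2}. The
deterministic scheme of \cite{LSS} needs bounded degrees and a field bounded
away from zero. On planar graphs both conditions can be dropped.

\begin{corol}
Let a planar graph have couplings $J_e>0$ and fields $h_v\ge0$, given by the
rational numbers $t_e=\tanh J_e$ and $s_v=\tanh h_v$. Then
\[
\sum_\sigma\exp\Big(\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v\Big)
\]
has an approximation scheme with running time $N^{O(\log^4N)}$.
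\end{corol}

\begin{proof}
The sum equals $2^n\prod_e\cosh J_e\prod_v\cosh h_v\cdot\sum_Sw(S)$, where $w$ is
the weight of Example 4, and $w(\emptyset)>0$. To compute $w(S)$, find an edge
set $F_0$ with $\partial F_0=S$ by linear algebra over $\mathbb F_2$. If there is
none, then $w(S)=0$. Otherwise $F\mapsto F\triangle F_0$ turns the sum over $F$
into $\prod_{e\in F_0}t_e$ times a sum over even subgraphs, with $t_e$ replaced
by $1/t_e$ on $F_0$. On a planar graph the last sum is a Pfaffian \cite{Fis}.
Now apply Theorem \ref{main}.
\end{proof}

\subsection{A conjecture}

Theorem \ref{main} does not give an approximation scheme for the permanent of a
general nonnegative matrix. In the vertex variables the terms are themselves
permanents. In the edge variables the terms are easy, but stability fails: for a
cycle of length $2l$ the perfect matching polynomial is a sum of two monomials,
which is $\alpha$-stable only if $\alpha\le\pi/(4l)$.

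We have not tried to optimize the exponent $\log^4N$, and we expect that the
quasi-polynomial overhead can be removed.

\begin{con}
Under the assumptions of Theorem \ref{main}, the sum $\sum_\sigma w(\sigma)$ can
be approximated within a factor $1\pm\varepsilon$ in deterministic time
polynomial in $n$, $L$ and $1/\varepsilon$.
\end{con}

\begin{thebibliography}{99}\small
\bibitem{AASV} Y. Alimohammadi, N. Anari, K. Shiragur and T.-D. Vuong,
Fractionally log-concave and sector-stable polynomials: counting planar
matchings and more, \emph{Proc. STOC}, 2021.
\bibitem{AOR} N. Anari, S. Oveis Gharan and A. Rezaei, Monte Carlo Markov chain
algorithms for sampling strongly Rayleigh distributions and determinantal point
processes, \emph{Proc. COLT}, 2016.
\bibitem{AOV} N. Anari, S. Oveis Gharan and C. Vinzant, Log-concave polynomials
I, \emph{Duke Math. J.} 170 (2021).
\bibitem{ABF} Y. Azar, A. Broder and A. Frieze, On the problem of approximating
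the number of bases of a matroid, \emph{Inform. Process. Lett.} 50 (1994).
\bibitem{Bar} A. Barvinok, \emph{Combinatorics and Complexity of Partition
Functions}, Springer, 2016.
\bibitem{BGKNT} M. Bayati, D. Gamarnik, D. Katz, C. Nair and P. Tetali, Simple
deterministic approximation algorithms for counting matchings, \emph{Proc.
STOC}, 2007.
\bibitem{CHHL} E. Chattopadhyay, P. Hatami, K. Hosseini and S. Lovett,
Pseudorandom generators from polarizing random walks, \emph{Theory Comput.} 15
(2019).
\bibitem{CE} Y. Chen and R. Eldan, Localization schemes: a framework for proving
mixing bounds for Markov chains, \emph{Proc. FOCS}, 2022.
\bibitem{COSW} Y.-B. Choe, J. Oxley, A. Sokal and D. Wagner, Homogeneous
multivariate polynomials with the half-plane property, \emph{Adv. Appl. Math.}
32 (2004).
\bibitem{DJ} D. Dong and V. Jain, A deterministic $(1+\varepsilon)^n$
approximation for the permanent of a nonnegative matrix, arXiv:2609.11049.
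\bibitem{Edm} J. Edmonds, Paths, trees, and flowers, \emph{Canad. J. Math.} 17
(1965).
\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a
stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{FM} T. Feder and M. Mihail, Balanced matroids, \emph{Proc. STOC}, 1992.
\bibitem{Fis} M. E. Fisher, On the dimer solution of planar Ising models,
\emph{J. Math. Phys.} 7 (1966).
\bibitem{FG} S. Friedland and L. Gurvits, Generalized Friedland-Tverberg
inequality: applications and extensions, arXiv preprint, 2006.
\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems,
\emph{Comm. Math. Phys.} 25 (1972).
\bibitem{JPSS} V. Jain, W. Perkins, A. Sah and M. Sawhney, Approximate counting
and sampling via local central limit theorems, \emph{Proc. STOC}, 2022.
\bibitem{Jer} M. Jerrum, Two-dimensional monomer-dimer systems are
computationally intractable, \emph{J. Stat. Phys.} 48 (1987); erratum, 59
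(1990).
\bibitem{JS} M. Jerrum and A. Sinclair, Approximating the permanent, \emph{SIAM
J. Comput.} 18 (1989).
\bibitem{JS2} M. Jerrum and A. Sinclair, Polynomial-time approximation
algorithms for the Ising model, \emph{SIAM J. Comput.} 22 (1993).
\bibitem{JSV} M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time
approximation algorithm for the permanent of a matrix with nonnegative entries,
\emph{J. ACM} 51 (2004).
\bibitem{Kas} P. W. Kasteleyn, Graph theory and crystal physics, in \emph{Graph
Theory and Theoretical Physics}, Academic Press, 1967.
\bibitem{KM} D. Koller and N. Megiddo, Constructing small sample spaces
satisfying given constraints, \emph{SIAM J. Discrete Math.} 7 (1994).
\bibitem{KLM} S. Kudria, J. Luo and M. Majid, Subexponential approximation of
the permanent in deterministic polynomial time, arXiv:2609.10516.
\bibitem{LY} T. D. Lee and C. N. Yang, Statistical theory of equations of state
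and phase transitions II, \emph{Phys. Rev.} 87 (1952).
\bibitem{LL} C. Litterer and T. Lyons, High order recombination and an
application to cubature on Wiener space, \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{LSS} J. Liu, A. Sinclair and P. Srivastava, The Ising partition
function: zeros and deterministic approximation, \emph{J. Stat. Phys.} 174
(2019).
\bibitem{OAI} OpenAI, A fully polynomial randomized approximation scheme for
perfect matchings in general graphs, preprint, github.com/openai/math, 2026.
\bibitem{PR} V. Patel and G. Regts, Deterministic polynomial-time approximation
algorithms for partition functions and graph polynomials, \emph{SIAM J. Comput.}
46 (2017).
\bibitem{Rag} P. Raghavan, Probabilistic construction of deterministic
algorithms: approximating packing integer programs, \emph{J. Comput. System
Sci.} 37 (1988).
\end{thebibliography}

\end{document}
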